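\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[hidelinks]{hyperref}
\newcommand\C{\mathbb C}\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}\newcommand\T{\mathbb T}
\newcommand\kk{\mathfrak k}\newcommand\ttt{\mathfrak t}
\newcommand\cc{\mathsf c}\newcommand\sS{\mathsf S}
\newcommand\OO{\mathcal O}\newcommand\KK{\mathcal K}\newcommand\LL{\mathcal L}
\newcommand\reg{\mathrm{reg}}\newcommand\tor{\mathrm{tor}}
\newcommand\eps{\epsilon}\newcommand\bs{{\overline\sigma}}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
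\newtheorem{data}[theorem]{Data}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Collective integrable systems with isotropic fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact connected Lie group $K$ we construct a completely integrable system on $\Lie(K)^*$ with the three properties established by Hoffman and Lane (a dense torus action, preservation of complexity, and convexity) and two more. Every fiber is a finite disjoint union of smooth isotropic submanifolds of a coadjoint orbit. A fiber is Bohr--Sommerfeld exactly when it lies over a lattice point, boundary points included. Consequently the number of Bohr--Sommerfeld fibers of any compact prequantized multiplicity-free manifold equals its Riemann--Roch number. An example shows that the fibers cannot in general be made manifolds.

The systems are limits of Moser flows on a fixed variety, along which the symplectic form degenerates. By a separate short argument we also prove the Karshon--Tolman conjecture on the Gromov width of coadjoint orbits.
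\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singular fibers of collective integrable systems and their role in geometric quantization. Let $K$ be a compact connected Lie group with Lie algebra $\kk$. A completely integrable system\footnote{As in \cite{HL}, this means a continuous map whose components, on an open dense subset of each orbit-type stratum $\Sigma\subset\kk^*$, are smooth, Poisson commute, and have rank $\dim\Sigma$ minus half the dimension of the orbits in $\Sigma$.} on $\kk^*$ can be pulled back by the moment map of any Hamiltonian $K$-manifold, and the resulting commuting functions are called \emph{collective}. When the fibers of such a system are isotropic, they form a singular real polarization. Its quantization has one basis vector for each Bohr--Sommerfeld fiber, and one expects it to agree with the quantization given by any other polarization.

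The model is the Gelfand--Zeitlin system of Guillemin and Sternberg \cite{GS}. It generates a torus action on a dense set, its image is a polyhedral cone, and the lattice points of that cone index bases of the irreducible representations of $U(n)$. Its singular fibers are also understood. They are smooth and isotropic, by work of Cho--Kim--Oh \cite{CKO} and Bouloc--Miranda--Zung \cite{BMZ}; see also \cite{CL}. These results use the explicit formula for the system in terms of eigenvalues.

For arbitrary $K$, the strongest known result is due to Hoffman and Lane \cite[Theorem 1.1]{HL}. Extending the toric degeneration method of Harada and Kaveh \cite{HK}, they construct a system with properties (A)--(C) below. It has since been used to abelianize symplectic quotients, most recently in \cite{CP}. Their system is a $C^0$ limit of gradient Hamiltonian flows. Its singular fibers are shown to be connected, but not to be isotropic, and their Bohr--Sommerfeld property is not decided. Accordingly, the independence of polarization result in \cite[Example 6.14]{HL} omits all lattice points on the boundary of the cone. In \cite{CW}, which treats $T^*U(n)$, those points are added by convention.

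We construct systems for which all fibers are under control. Replacing $K$ by a finite cover, we assume throughout that $K$ is the product of a simply connected group and a torus. This changes neither $\kk^*$ nor the generality of the results. Let $T\subset K$ be a maximal torus, and let $\T$ be a torus of dimension $\frac12(\dim K+\dim T)$ with weight lattice $L$. Let $C\subset\Lie(\T)^*$ be the cone of a toric degeneration of base affine space, as in Section~\ref{s:base}. Every cone allowed in \cite{HL} qualifies, in particular every extended string cone. It has a linear projection $\cc$ onto the positive chamber $\ttt_+^*$. For an open face $\sigma$ of $\ttt^*_+$, let $C^\sigma_\reg$ be the set of smooth points of the cone $C\cap\cc^{-1}(\bs)$ that lie over $\sigma$.

\begin{theorem}\label{main}
There is a completely integrable system $F\colon\kk^*\to\Lie(\T)^*$ that maps each coadjoint orbit $\OO_\lambda$ onto $\Delta_\lambda=C\cap\cc^{-1}(\lambda)$ and has the following properties. Let $(M,\omega,\mu)$ be any connected Hamiltonian $K$-manifold, let $\sigma$ be its principal face, and put $\mu_\T=F\circ\mu$.
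\begin{enumerate}[label=(\Alph*)]
\item The set $D=\mu_\T^{-1}(C^\sigma_\reg)$ is connected, open and dense, and $\mu_\T|_D$ is the moment map of a Hamiltonian $\T$-action.\footnote{This description of $D$ is the one proved in \cite[Proposition 6.10(iii)]{HL}.}
\item The $\T$-action on $D$ and the $K$-action on $M$ have the same complexity.
\item If $\mu$ is proper, then $\mu_\T$ has connected fibers and convex image $C\cap\cc^{-1}(\mu(M)\cap\ttt_+^*)$. The image is a polytope if $M$ is compact.
\end{enumerate}
Moreover:
\begin{enumerate}[label=(\Alph*),start=4]
\item Every fiber of $F$ is a finite disjoint union of connected, smooth, embedded, isotropic submanifolds of a coadjoint orbit. For every open face $\sigma$, the complement of $F^{-1}(C^\sigma_\reg)$ in $K\cdot\sigma$ is a finite union of immersed submanifolds of codimension at least two.
\item Let $\lambda$ be a dominant integral weight and $p\in\Delta_\lambda$. Then $F^{-1}(p)\subset\OO_\lambda$ is Bohr--Sommerfeld if and only if $p\in L$. Thus $\OO_\lambda$ has exactly $\dim V_\lambda$ Bohr--Sommerfeld fibers.
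\end{enumerate}
\end{theorem}

Here a subset is \emph{Bohr--Sommerfeld} if the prequantum line bundle has a nonzero \emph{flat section} over it, meaning a continuous section that is parallel along every Lipschitz path in the subset. For a connected submanifold this is the usual condition.

One would like each fiber in (D) to be a single manifold, as for Gelfand--Zeitlin systems. This is false in the generality of the theorem. Example~\ref{sharp} gives a cone for $SU(2)\times SU(2)$ whose toric part alone forces a fiber that is not a manifold. We do not know whether every $K$ has \emph{some} cone with smooth fibers. Our map is also different from the map of \cite{HL}. We make no claim about the fibers of theirs, and we do not claim that the projection $\kk^*\to\ttt^*$ factors through ours, as it does through theirs.

\subsection*{Outline of Proof}
Like Hoffman and Lane, we work on the affine closure $X$ of base affine space and then divide by $T$. Instead of flowing to the toric fiber of the degeneration, we stop at a nearby fiber $Y\cong X$ and degenerate its symplectic form. The limit form has a potential that locally depends only on the largest coordinates. The Moser flow almost conserves one function for each coordinate, and the limits of these functions define the system. Trajectories that belong to singular fibers are trapped in regions where the flow is asymptotically a fiberwise gradient flow. We arrange that this gradient flow is Morse--Bott on \emph{every} fiber. Then the singular fibers are unions of stable manifolds, and the Liouville form can be computed on them. This gives both (D) and (E).

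Several ideas come from elsewhere. The continuity of the stratified flow is an adaptation of \cite{HL}. Isotropic skeleta appear as complements of standard models in Biran's work \cite{Bi}, and as singular fibers of torus fibrations in that of Evans and Mauri \cite{EM}. Making a nearby fiber exactly toric on a large set is in the spirit of tropical localization \cite{Ab}.

\subsection*{Applications}
The first application is independence of polarization with no fibers left out. Call $M$ \emph{multiplicity-free} if each nonempty $\mu^{-1}(\OO_\lambda)$ is a single orbit. For compact $M$ this is equivalent to complexity zero \cite{Wo}.

\begin{corollary}\label{RR}
Let $M$ be a compact connected multiplicity-free Hamiltonian $K$-manifold with an equivariant prequantum line bundle $\LL$. Every fiber of $\mu_\T$ is a finite union of isotropic submanifolds. The number of Bohr--Sommerfeld fibers in $\mu^{-1}(\OO_\lambda)$ is the dimension of the $V_\lambda$-isotypic part of the equivariant index of $(M,\LL)$. In particular, the total number of Bohr--Sommerfeld fibers is $\int_Me^{c_1(\LL)}\mathrm{Td}(M)$.
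\end{corollary}

For $T^*K$ we recover a full Peter--Weyl basis (Example~\ref{PW}).

The other application in \cite{HL} is to the conjecture of Karshon and Tolman on Gromov width. The upper bound is due to Caviedes Castro \cite{CC}. The lower bound was known for rational orbits \cite{FLP}, for regular orbits \cite{AHLL}, and in the unitary and orthogonal cases treated in \cite{Pa}. In \cite[Theorem 6.15]{HL} the general case is reduced to a finite generation conjecture. We prove it unconditionally. The proof is a short application of an argument of Witt Nystr\"om \cite{WN} and does not depend on Theorem~\ref{main}.

\begin{theorem}\label{width}
Let $K$ be simple and $0\neq\lambda\in\ttt_+^*$. The Gromov width of $\OO_\lambda$ is
\[
2\pi\min\{\langle\lambda,\beta^\vee\rangle\mid\beta\text{ a root},\ \langle\lambda,\beta^\vee\rangle>0\}.
\]
\end{theorem}

The factor $2\pi$ reflects our normalization of weights.

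\section{Setup}

This section fixes conventions and describes the varieties and degenerations we use.

\subsection{Conventions}
A weight $\lambda\in\Lambda\subset\ttt^*$ of a compact torus $T$ corresponds to the character $\exp\xi\mapsto e^{i\langle\lambda,\xi\rangle}$. The complexification of $T$ is $H$. A Lie algebra element and its generating vector field have the same name. Moment maps satisfy $\omega(\xi,\cdot)=d\langle\mu,\xi\rangle$. Thus, if $\alpha$ is an invariant one-form, then $\xi\mapsto\alpha(\xi)$ is a moment map for $-d\alpha$. We call it the moment map of $\alpha$. Submanifolds are $C^\infty$, and are embedded unless we say otherwise.

A continuous complex function $s$ on a subset $Z$ is \emph{flat} for $\alpha$ if $s(\gamma(1))=e^{-i\int_\gamma\alpha}s(\gamma(0))$ for every Lipschitz path $\gamma\colon[0,1]\to Z$.

\subsection{Decomposed affine varieties}
Let $R=\bigoplus_{\lambda\in\Lambda}R_\lambda$ be a finitely generated graded domain with $R_0=\C$, whose weights generate a strongly convex cone $\Gamma$. Let $X=\spec R$. For an open face $\sigma$ of $\Gamma$, let $T^\sigma\subset T$ and $H^\sigma\subset H$ be the subtori annihilated by $\sigma$. The scheme-theoretic fixed locus of $H^\sigma$ is the reduced, irreducible variety $X^\bs=\spec\bigoplus_{\lambda\in\bs}R_\lambda$. The \emph{piece} $X^\sigma$ is obtained from it by removing the varieties attached to smaller faces. Put $m_\sigma=\dim_\C X^\sigma$. We assume:
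\begin{enumerate}[label=(X\arabic*)]
\item Each $X^\sigma$ is smooth, and $H/H^\sigma$ acts freely on it.
\item Whitney's condition (a) holds: any limit of tangent spaces to a piece, at points converging to $x\in X^\sigma$, contains $T_xX^\sigma$.
\end{enumerate}

\subsection{Toric degenerations}
\begin{data}\label{data}
We fix the following.
\begin{enumerate}[label=(\roman*)]
\item A compact torus $\T$ with weight lattice $L$, a full-dimensional rational cone $C\subset L_\R$, and generators $v_1,\dots,v_n$ of the semigroup $\sS=C\cap L$. These define an action of $\T_\C$ on $E=\C^n$ and the normal toric variety $X_\sS=\overline{\T_\C\cdot(1,\dots,1)}$.
\item A linear map $\cc\colon L\to\Lambda$ with all $\cc(v_j)\in\Gamma\setminus0$, and an equivariant closed embedding $X\subset E$, where the coordinate $z_j$ has $T$-weight $\cc(v_j)$.
\end{enumerate}
We require that the flat limit of $e(t)X$ as $t\to0$ be $X_\sS$, for every cocharacter $e$ of $\T$ in some nonempty open cone.
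\end{data}

Let $E^\bs$ be the span of the coordinate axes with $\cc(v_j)\in\bs$. Intersecting the family with $E^\bs$ keeps the graded summands of its coordinate ring with weights in $\bs$. So $e(t)X^\bs$ has flat limit $X_\sS^\bs$, the normal toric variety of the $m_\sigma$-dimensional cone $C^\bs=C\cap\cc^{-1}(\bs)$.

Let $U^\sigma$ be the smooth locus of $X_\sS^\sigma$. The open faces corresponding to its torus orbits form the set $C^\sigma_\reg$, which is convex and open in $C^\bs$. By normality, its complement in $C\cap\cc^{-1}(\sigma)$ consists of faces of dimension at most $m_\sigma-2$.

Fix $\xi_0\in\ttt$ such that all $d_j=\langle\cc(v_j),\xi_0\rangle$ are positive integers. The \emph{dilations} are the maps $z_j\mapsto r^{d_j/2}z_j$, $r>0$. They belong to $H$. Let $\mathcal E$ be their generator. A function or form is \emph{homogeneous} if dilation multiplies it by $r$.

\section{Stratified Moser flows}

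This section provides two tools. The first is Moser's theorem on the singular space $X$. The second is a family of potentials that ignore small coordinates. Throughout, $Y$ is the image of $X$ under an invertible diagonal matrix.

\subsection{Admissible forms}
\begin{definition}
A smooth, $T$-invariant, homogeneous one-form $\alpha$ on $E\setminus0$ is \emph{admissible} on $Y$ if $\alpha(\mathcal E)=0$ and $d\alpha(v,iv)>0$ for all nonzero Zariski tangent vectors $v$ of $Y\setminus0$.
\end{definition}

Admissible forms make up a convex set, and they satisfy $\alpha=\iota_{\mathcal E}d\alpha$. We extend their moment maps by zero at the origin.

\begin{lemma}\label{psi}
The moment map $\psi\colon Y\to\ttt^*$ of an admissible form is proper, and $\psi^{-1}(\sigma)=Y^\sigma$ for all $\sigma$.
\end{lemma}
\begin{proof}
Let $\xi\in\ttt$ be nonnegative on $\Gamma$. Each trajectory of $i\xi$ converges to a point fixed by $\xi$. Along it, $\alpha(\xi)$ has derivative $-d\alpha(\xi,i\xi)$ and tends to zero. Hence $\langle\psi(z),\xi\rangle\geq0$, with equality exactly when $\xi$ fixes $z$. This gives the second claim. Properness follows because $\langle\psi,\xi_0\rangle$ is homogeneous and positive away from the origin.
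\end{proof}

The proof of continuity below follows \cite[Proposition 3.12 and Lemma A.4]{HL}.

\begin{proposition}\label{moser}
Let $\alpha_s$ be a smooth path of admissible forms, parametrized by an interval containing $s_0$. Define $V_s$ on each piece by $\iota_{V_s}d\alpha_s=-\dot\alpha_s$. Its flow $\varphi_s$, starting at $s_0$, exists for all $s$. It consists of homeomorphisms of $Y$ that commute with $T$ and with dilations. On each piece, $\varphi_s$ is a diffeomorphism and $\varphi_s^*\alpha_s=\alpha_{s_0}$.
\end{proposition}
\begin{proof}
Along the flow, $\alpha_s(\xi)$ has derivative $\dot\alpha_s(\xi)+d\alpha_s(V_s,\xi)=0$ for $\xi\in\ttt$. By Lemma~\ref{psi}, a trajectory therefore stays in a compact subset of its piece during any compact time interval. So the flow exists. Since $\alpha_s(V_s)=\dot\alpha_s(\mathcal E)=0$, Cartan's formula gives $\varphi_s^*\alpha_s=\alpha_{s_0}$. Equivariance is clear.

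We claim that $V_s(z)$ is continuous in $(s,z)$ for $z\ne0$. It is locally bounded, by positivity of $d\alpha_s(v,iv)$ on the closed set of unit Zariski tangent vectors. Let $(s_k,z_k)\to(s,z)$ with $z\in Y^\sigma$. Pass to a subsequence such that the $z_k$ lie in one piece, its tangent spaces converge to a complex subspace $\Pi$, and $V_{s_k}(z_k)\to V'\in\Pi$. Then $\iota_{V'}d\alpha_s=-\dot\alpha_s$ on $\Pi$, and $T_zY^\sigma\subset\Pi\subset T_zY$ by (X2). Because the fixed scheme is reduced, $T_zY^\sigma$ is the $T^\sigma$-fixed part of $T_zY$. The covector $\iota_{V_s(z)}d\alpha_s+\dot\alpha_s$ is $T^\sigma$-invariant and vanishes on this fixed part, so it vanishes on $T_zY$. Nondegeneracy on $\Pi$ gives $V'=V_s(z)$, proving the claim.

If $z_k\to z\neq0$, then by Arzel\`a--Ascoli the trajectories of $z_k$ subconverge to an integral curve through $z$. The moment map of $\alpha_s$ is constant along this curve, so the curve stays in one piece and is the trajectory of $z$. Thus $\varphi_s$ is continuous at $z$. Continuity at $0$ follows from homogeneity, and the inverse flow is treated in the same way.
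\end{proof}

\subsection{Potentials}\label{s:pot}
Let $\chi\colon[0,\infty)\to[0,\infty)$ be smooth, convex and not identically zero, with $\chi(0)=0$. The equation
\[
\sum_j\chi(x_j)=1,\qquad x_j=|z_j|^2\rho^{-d_j},
\]
defines a smooth, positive, homogeneous function $\rho$ on $E\setminus0$. It is invariant under the rotation $\partial/\partial\theta_j$ of each coordinate. Near any point it is independent of the coordinates for which $\chi$ vanishes near $x_j$. Differentiating the equation twice gives
\begin{gather}
\im\partial\rho=\sum_ja_j\,d\theta_j,\qquad a_j=\frac{\rho\,x_j\chi'(x_j)}{\sum_kd_kx_k\chi'(x_k)},\label{aj}\\
\frac{\partial\bar\partial\rho}{\rho}=|\partial\log\rho|^2+\frac{\sum_j\big(\chi'(x_j)+x_j\chi''(x_j)\big)\rho^{-d_j}|dz_j-d_jz_j\,\partial\log\rho|^2}{\sum_kd_kx_k\chi'(x_k)}.\label{levi}
\end{gather}
So $\rho$ is plurisubharmonic. On compact sets its Levi form dominates a multiple of $|\partial\rho|^2$. On compact subsets of $\{a_j>0\}$ it dominates a multiple of $|dz_j|^2$.

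We use three such potentials. Let $\rho_0$ come from a function $\chi$ that vanishes exactly on $[0,1]$, and put
\[
y_j=|z_j|^2\rho_0^{-d_j},\qquad \Sigma=\{\rho_0=1\}.
\]
Let $\rho_2$ come from $\chi(x)=x$; it is strictly plurisubharmonic. Let $\rho_1$ come from a function $\chi(x)\leq x$ that vanishes exactly on $[0,\eta_1]$, where $\eta_1>0$. Write
\[
\alpha_k=\im\partial\rho_k=\sum_ja_{k,j}\,d\theta_j,\qquad\Omega_k=d\alpha_k.
\]
Note that $a_{0,j}>0$ exactly when $y_j>1$. Since $\rho_1\leq\rho_2$, we can fix $\eta_1$ so small that $a_{1,j}>0$ whenever $y_j\geq\frac12$. Then fix $0<\eta<\frac12$ such that $y_j\leq\eta$ implies $|z_j|^2\rho_1^{-d_j}<\eta_1$. Call $j$ \emph{visible} at $z$ if $y_j(z)\geq\eta$. Near $z$, both $\rho_0$ and $\rho_1$ depend only on the coordinates visible at $z$.

\section{From toric degenerations to isotropic fibrations}

The main result of this section is the following. It applies to any $X$ satisfying (X1) and (X2), for instance to the affine cone over a smooth projective variety.

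\begin{theorem}\label{general}
Fix Data~\ref{data} and an admissible form $\alpha$ on $X$ with moment map $\psi$. There is a continuous, proper, surjective, $T$-invariant map $\Phi\colon X\to C$ with $\cc\circ\Phi=\psi$ such that:
\begin{enumerate}[label=(\alph*)]
\item For each $\sigma$, the open subset $D^\sigma=\Phi^{-1}(C^\sigma_\reg)$ of $X^\sigma$ has a diffeomorphism $\iota$ onto $U^\sigma$ that takes $d\alpha$ to a $\T$-invariant K\"ahler form and $\Phi$ to the $\T$-moment map of $\iota_*\alpha$.
\item The set $X^\sigma\setminus D^\sigma$ is a finite union of $T$-invariant immersed submanifolds of codimension at least two. It has measure zero in $\psi^{-1}(\lambda)$ for every $\lambda\in\sigma$.
\item Every fiber of $\Phi$ is connected, and is a finite disjoint union of connected $T$-invariant isotropic submanifolds of a piece.
\item The space of flat functions on $\Phi^{-1}(p)$ has dimension one if $p\in\sS$, and is zero otherwise.
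\end{enumerate}
\end{theorem}

Section~\ref{s:fiber} chooses a fiber of the degeneration, and Section~\ref{s:limit} constructs $\Phi$. The remaining subsections treat the regular fibers, the singular fibers and the flat functions in turn. The piece $\{0\}$ needs no argument and is ignored.

\subsection{Choosing a fiber}\label{s:fiber}
For $w\subset\{1,\dots,n\}$ put $C_w=\sum_{j\in w}\R_{>0}v_j$. Let $\sigma(w)$ be the open face containing $\cc(C_w)$. Let $T_w\subset T/T^{\sigma(w)}$ and $H_w\subset H/H^{\sigma(w)}$ be the subgroups fixing $z_j$ for all $j\in w$. A \emph{triangulation} is a simplicial complex $\KK$ such that $(v_j)_{j\in w}$ is linearly independent for each $w\in\KK$, and the cones $C_w$, $w\in\KK$, partition $C$.

For $w\neq\emptyset$, let $\pi\colon E\to\C^w$ be the projection, and put
\[
O_w=\{y_j>1\text{ for }j\in w,\ \ y_j<\tfrac12\text{ for }j\notin w\},\qquad B_w=O_w\cap\C^w.
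\]
On $O_w$, the function $\rho_0$ is the pullback of a strictly plurisubharmonic function on $B_w$. The map
\begin{equation}\label{base}
(a_{0,j},\theta_j)_{j\in w}\colon B_w\to\R_{>0}^w\times(\R/2\pi\Z)^w
\end{equation}
is a diffeomorphism. Indeed, $(|z_j|)\mapsto(a_{0,j})$ is a local diffeomorphism by strict plurisubharmonicity, and it is proper by \eqref{aj}.

\begin{proposition}\label{fiber}
There are a triangulation $\KK$, a positive diagonal matrix $g$, and a cocharacter $e$ as in Data~\ref{data}, such that $Y_t=ge(t)X$ and $Y_0=gX_\sS$ have the following properties for all small $t>0$.
\begin{enumerate}[label=(Y\arabic*)]
\item At each nonzero point of $Y_t\cup Y_0$, the visible indices form a simplex of $\KK$.
\item If $z\in Y_t^\sigma\cap\Sigma$ has visible set $J$, then the projection $T_zY_t^\sigma\to\C^J$ has a right inverse of norm at most $2$.
\item For each nonempty $w\in\KK$ there are $H$-invariant regular functions $f_{w,1},\dots,f_{w,n}$ on $\{z_j\neq0\text{ for }j\in w\}$ with the following property. For any $s\geq0$, restrict
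\[
s\rho_1+\rho_2+\rho_0\sum_k|f_{w,k}|^2
\]
to any fiber of $\pi\colon Y_t^{\sigma(w)}\cap O_w\to B_w$. At each critical point, $y_j<\eta$ for all $j\notin w$, and the kernel of the Hessian is the tangent space to the $T_w$-orbit.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. From now on we use $g$ to regard $U^\sigma$ as a subset of $Y_0$.

Call a nonempty $w\in\KK$ \emph{regular} if $C_w\subset C^{\sigma(w)}_\reg$, and \emph{singular} otherwise. A singular simplex has $|w|\leq m_{\sigma(w)}-2$. Define closed subsets of $E\setminus0$ by
\begin{align*}
Q^\sigma&=\bigcup_{w\text{ regular},\ \sigma(w)=\sigma}\{z\in E^\bs\setminus0\mid y_j\geq1\text{ for }j\in w\},\\
O'_w&=\{y_j\geq\tfrac34\text{ for }j\in w,\ \ y_j\leq\tfrac23\text{ for }j\notin w\}\qquad(w\text{ singular}).
\end{align*}
These sets are pairwise disjoint. This is clear for two sets $O'_w$, and the sets $Q^\sigma$ lie in different pieces of $E$. If $O'_w$ met the part of $Q^\sigma$ indexed by $w'$, then $w'\subset w$ and $\sigma(w)=\sigma$, so $w$ would be regular. The orbit--face correspondence also gives $Y_0\cap Q^\sigma\subset U^\sigma$.

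\begin{lemma}\label{tailor}
There is an isotopy $h_t$ of $E\setminus0$, defined for small $t\geq0$ and starting at the identity, that commutes with $T$ and with dilations. It preserves $\rho_0$, $\alpha_0$ and $\alpha_1$, and it preserves $z_j$ wherever $y_j>\eta$. It is the identity on each $O'_w$, and $h_t(Y_0\cap Q^\sigma)=Y_t\cap Q^\sigma$ for all $\sigma$.
\end{lemma}
\begin{proof}
Let $z\in Y_0\cap Q^\sigma\cap\Sigma$ have visible set $J$. By flatness, the total space $\mathcal Y^\bs$ of the family $Y_t^\bs$ is smooth over the $t$-line at $(z,0)$. By (Y1) the $v_j$, $j\in J$, are independent, so $((z_j)_{j\in J},t)$ is a submersion on $\mathcal Y^\bs$ there. Hence, near $(z,0)$ in $E\times\R$, there is a field $\partial_t+W$ tangent to $\mathcal Y^\bs$ with $dz_j(W)=0$ for $j\in J$. Shrink the neighborhood so that no other index is visible on it, and so that it misses the sets $O'_w$ and the other sets $Q^\tau$.

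Add the local fields $W$ using cutoff functions that sum to one near the compact sets $(Y_0\cap Q^\sigma\cap\Sigma)\times0$. Restrict the sum to $\Sigma$, extend it by dilations, and average over $T$. The resulting field $W_t$ annihilates all visible coordinates and vanishes on each $O'_w$. Its flow $h_t$ has the stated invariance properties and preserves $Q^\sigma$. For small $t$, the field $\partial_t+W_t$ is tangent to $\mathcal Y^\bs$ near every point of $Y_t\cap Q^\sigma$. So the set of times at which a trajectory in $Q^\sigma$ lies in $Y_t$ is open and closed.
\end{proof}

Fix $t>0$ so small that the results above apply and $((h_t)_*\Omega_2)(v,iv)>0$ for all $v\ne0$. Write $Y=Y_t$ and $h=h_t$.

\subsection{The limit map}\label{s:limit}
Choose smooth functions $\beta_\pm$ such that $\beta_+=0$ on $[0,\frac34]$, $\beta_+=1$ on $[1,\infty)$, $\beta_-=1$ on $[0,\frac12]$, and $\beta_-=0$ on $[\frac23,\infty)$. Put
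\[
\beta_w=\rho_0^{1/2}\prod_{j\in w}\beta_+(y_j)\prod_{j\notin w}\beta_-(y_j),\qquad P=\sum_{w\text{ singular}}\ \sum_k\beta_w^2|f_{w,k}|^2.
\]
For real $\beta$ and holomorphic $f$, completing the square gives
$\partial\bar\partial(\beta^2|f|^2)\geq|f|^2(\partial\bar\partial\beta^2-4|\partial\beta|^2)$.
Locally $\beta_w$ depends only on coordinates with $y_j\geq\frac12$. By \eqref{levi} and homogeneity, $P+N\rho_1$ is therefore plurisubharmonic for some $N>0$. For $\kappa,\eps\in(0,1]$ define
\[
\alpha_*=h_*\alpha_2+\im\partial(P+N\rho_1),\qquad\alpha'=\alpha_1+\kappa\alpha_*,\qquad\alpha^\eps=\alpha_0+\eps\alpha'.
\]
These forms are admissible on $Y$.

Transport $\alpha$ to $Y$ by $ge(t)$. Apply Proposition~\ref{moser} to the segment from this form to $\alpha^1$, and then to the path $\alpha^\eps$, whose Moser field we denote by $V_\eps$. We obtain equivariant homeomorphisms
\[
\varphi_\eps\colon X\to Y,\qquad\varphi_\eps^*\alpha^\eps=\alpha\qquad(0<\eps\leq1).
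\]

By homogeneity it suffices to study trajectories of points with $\langle\psi(x),\xi_0\rangle=1$. They satisfy $\rho_0+\eps\alpha'(\xi_0)=1$, so they lie in a compact subset of $E\setminus0$ that does not depend on $\kappa$. The constants implied by $\lesssim$ are independent of $x$, $\eps$ and $\kappa$.

\begin{lemma}\label{estimate}
Along these trajectories,
\[
\Omega_0(V_\eps,iV_\eps)\lesssim\frac1\eps,\qquad\Big|\frac{d}{d\eps}\big((a_{0,j}+\eps a_{1,j})\circ\varphi_\eps\big)\Big|\lesssim\sqrt\kappa.
\]
\end{lemma}
\begin{proof}
Write $V=V_\eps$ and $\nu^2=\Omega_1(V,iV)+\kappa|V|^2$. Evaluate Moser's equation on $iV$. By \eqref{levi} we have $|\alpha_1(iV)|^2\lesssim\Omega_1(V,iV)$, and so
\[
\Omega_0(V,iV)+\eps\nu^2\lesssim|\alpha'(iV)|\lesssim\nu.
\]
Hence $\nu\lesssim1/\eps$. This gives the first estimate, and also $\eps\sqrt\kappa\,|V|\lesssim1$.

By (Y2) there is a vector $\tau$ tangent to the piece, with $|\tau|\lesssim1$, whose visible coordinates are those of $\partial/\partial\theta_j$. The forms $\alpha_0,\alpha_1,\Omega_0,\Omega_1$ do not distinguish these two vectors. The derivative in question is therefore
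\[
\alpha_1(\tau)+(\Omega_0+\eps\Omega_1)(V,\tau)=-\kappa\alpha_*(\tau)-\eps\kappa\,d\alpha_*(V,\tau),
\]
where we used Moser's equation again. The right side is $O(\sqrt\kappa)$.
\end{proof}

It follows that the limits
\[
A_j=\lim_{\eps\to0}a_{0,j}\circ\varphi_\eps
\]
exist locally uniformly. They are continuous, homogeneous and $T$-invariant. For normalized $x$,
\begin{equation}\label{close}
\big|A_j(x)-(a_{0,j}+\eps a_{1,j})(\varphi_\eps x)\big|\lesssim\eps\sqrt\kappa.
\end{equation}
On compact subsets of $\{A_j>0\}$, Lemma~\ref{estimate} and \eqref{levi} give $dz_j(V_\eps)=O(\eps^{-1/2})$ for small $\eps$. This is integrable, so $z_j\circ\varphi_\eps$ converges uniformly there. In particular,
\[
\Theta_j=\lim_{\eps\to0}\theta_j\circ\varphi_\eps\colon\{A_j>0\}\to\R/2\pi\Z
\]
is continuous. Define
\[
\Phi=\sum_jA_jv_j.
\]
The flow conserves the $T$-moment map, so $\cc\circ\Phi=\psi$. Hence $\Phi$ is proper. By (Y1), the set $\{j\mid A_j(x)>0\}$ is a simplex of $\KK$. It equals $w$ exactly when $\Phi(x)\in C_w$.

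We now fix $\kappa$. If $x$ is normalized and $A_j(x)=0$, then \eqref{close} gives $a_{1,j}(\varphi_\eps x)\lesssim\sqrt\kappa$ for \emph{all} $\eps$. Take $\kappa$ so small that this bound is less than the minimum of $a_{1,j}$ on the part of our compact set where $y_j\geq\frac12$. Together with the convergence $a_{0,j}\circ\varphi_\eps\to A_j$, this proves the following.

\begin{lemma}\label{trap}
For each compact subset of $C_w$ there are $\eps_0>0$ and a compact subset of $O_w$ that contains $\varphi_\eps(x)$ whenever $\Phi(x)$ lies in the first set and $\eps\leq\eps_0$.\qed
\end{lemma}

\subsection{The regular fibers}
\begin{proof}[Proof of Theorem~\ref{general}(a)]
Consider the $\T$-invariant forms
\[
\alpha^\eps_\tor=\alpha_0+\eps\big((1+\kappa N)\alpha_1+\kappa\alpha_2\big)
\]
on $Y_0$, with $\T$-moment maps $\Psi^\eps$. For $\eps>0$ their differentials are K\"ahler. On each complex orbit, $\Psi^\eps$ is the gradient of a strictly convex function comparable to $\sum e^{\langle v_j,\cdot\rangle/d_j}$, the sum being over the nonzero coordinates. So, as usual \cite[Section 4.2]{Fu}, it maps that orbit onto the corresponding open face of $C$, and its fibers are the $\T$-orbits.

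Let $\varphi^\tor_\eps$ be the Moser flow of these forms on $U^\sigma$, starting at $\eps=1$. It conserves $\Psi^\eps$, so it exists for all $\eps\in(0,1]$. Its generator is the gradient of an invariant function for an invariant K\"ahler metric. It is therefore tangent to the orbits of $\exp(i\Lie\T)$, and the flow preserves the argument of every nonzero coordinate.

Let $Q^\sigma_\circ\subset Q^\sigma$ be the open subset of $E^\bs$ defined by the strict inequalities $y_j>1$. By Lemma~\ref{tailor}, $h$ is a diffeomorphism from $Y_0\cap Q^\sigma_\circ$ to $Y\cap Q^\sigma_\circ$. It pulls $\alpha^\eps$ back to $\alpha^\eps_\tor$, since $P$ vanishes near $Q^\sigma$. So it matches the two Moser fields. By (Y1), a point of $Y^\sigma$ or $Y_0^\sigma$ at which $\sum a_{0,j}v_j\in C^\sigma_\reg$ belongs to $Q^\sigma_\circ$. Hence trajectories of points of $D^\sigma$, and toric trajectories of points of $U^\sigma$, lie in $Q^\sigma_\circ$ for all small $\eps$, locally uniformly in the point. Thus
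\[
\iota=(\varphi_\eps^\tor)^{-1}\circ h^{-1}\circ\varphi_\eps\colon D^\sigma\to U^\sigma
\]
is locally independent of small $\eps$. The reverse composition defines its inverse. We have $\iota^*\alpha^1_\tor=\alpha$ and $\Psi^1\circ\iota=\Phi$.
\end{proof}

The proof also shows that
\begin{equation}\label{angle}
\Theta_j=\theta_j\circ\iota\quad\text{on }D^\sigma\cap\{A_j>0\}.
\end{equation}
Since $\Phi$ is proper and its image is dense in $C$, it is surjective.

\subsection{The singular fibers}
\begin{proposition}\label{stable}
Let $w$ be singular and $\sigma=\sigma(w)$. The set $\Phi^{-1}(C_w)$ is a finite disjoint union of $T$-invariant injectively immersed submanifolds of $X^\sigma$. On each of them, $(A_j,\Theta_j)_{j\in w}$ is a smooth submersion and
\begin{equation}\label{liouville}
\alpha=\sum_{j\in w}A_j\,d\Theta_j.
\end{equation}
For $p\in C_w$, the fiber $\Phi^{-1}(p)$ is a finite disjoint union of connected, $T$-invariant, embedded isotropic submanifolds on which \eqref{liouville} holds.
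\end{proposition}
\begin{proof}
On $O_w$ we have $\alpha'=\im\partial\rho'$, where $\rho'$ is strictly plurisubharmonic and is a positive multiple of a function as in (Y3). By (Y2), $\pi\colon Y^\sigma\cap O_w\to B_w$ is a submersion. Split the tangent bundle into $\ker d\pi$ and its $d\alpha'$-orthogonal complement. The form $d\alpha^\eps$ is block diagonal. It equals $\eps\,d\alpha'$ on the first summand, and on the second it stays nondegenerate at $\eps=0$. Consequently
\[
-\eps V_\eps=\mathcal G+\eps\mathcal H_\eps,
\]
where $\mathcal G$ is half the gradient of $\rho'$ along the fibers, and $\mathcal H_\eps$ is smooth across $\eps=0$. In the time $s=-\log\eps$, our trajectories are those of the smooth autonomous field
\[
\mathcal V=\mathcal G+\eps\mathcal H_\eps-\eps\,\partial_\eps.
\]

The zero set of $\mathcal V$ is $\mathcal C\times0$, where $\mathcal C$ is the fiberwise critical set of $\rho'$. By (Y3) and the freeness of the $T_w$-action, $\mathcal C$ is a manifold and $\pi\colon\mathcal C\to B_w$ is a proper submersion. Its fibers are finite unions of $T_w$-orbits. In particular, $\mathcal C$ has finitely many components. At a zero, the linearization of $\mathcal V$ is block triangular. The diagonal blocks are $-1$ in the $\eps$-direction, $0$ in the base directions, and half the Hessian of $\rho'$ in the fiber directions. So $\mathcal C\times0$ is a normally hyperbolic manifold of zeros.

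We use the stable manifold theorem in the following form \cite[Theorem 9.1]{Fe}, \cite[Theorem 4.1]{HPS}. Near a compact part of such a manifold, all forward orbits that remain nearby lie in a smooth local stable manifold. This manifold is smoothly fibered over the zeros by strong stable discs, and the flow on it converges in $C^1$ to the projection.

\textbf{Convergence.} Let $\Phi(x)\in C_w$. By Lemma~\ref{trap} the trajectory of $x$ eventually stays in a compact subset of $Y^\sigma\cap O_w$. There,
\begin{equation}\label{energy}
\frac{d\pi}{ds}=O(\eps),\qquad\frac{d\rho'}{ds}=2|\mathcal G|^2+O(\eps).
\end{equation}
So $\pi$ converges, $\int|\mathcal G|^2ds<\infty$, and $\mathcal G\to0$. The trajectory thus approaches a single critical $T_w$-orbit. By the stable manifold theorem it converges to a point $\ell(x)\in\mathcal C$. Conversely, if a trajectory converges to a point of $\mathcal C$, then $\Phi(x)\in C_w$.

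Hence $\varphi_1$ identifies $\Phi^{-1}(C_w)$ with the transverse slice $\{\eps=1\}$ of the global stable manifold. It is a union of injectively immersed manifolds, one for each component of $\mathcal C$, and $\ell$ is a submersion on each. The fibers of $\ell$ are connected. Indeed, $\eps$ is a submersion on a strong stable disc, so the orbits in it with $\eps>0$ are parametrized by an open hemisphere. Now $(A_j,\Theta_j)_{j\in w}$ is the composition of $\ell$, $\pi$ and \eqref{base}, so it is a submersion. Letting $\eps\to0$ in $\alpha=\varphi_\eps^*\alpha^\eps$ gives $\alpha=\ell^*\alpha_0$, which is \eqref{liouville}. In particular, the level sets of $(A_j)$ are isotropic.

\textbf{Embeddedness.} Fix $c\in\mathcal C$ and a small invariant neighborhood $\mathcal N$ of $(T\cdot c)\times0$ in which the stable manifold theorem applies. Let $r>0$ be much smaller than $\mathcal N$, and let $\mathcal C'\subset\mathcal C$ be the open $r$-neighborhood of $T\cdot c$. Suppose that a trajectory with limit in $\mathcal C'$ comes within $r$ of $(T\cdot c)\times0$ and later leaves $\mathcal N$. After the first of these times, $\pi$ changes by only $O(r)$, by \eqref{energy} and Lemma~\ref{trap}. On its way out, the trajectory therefore crosses a fixed shell on which $|\mathcal G|$ is bounded below. By \eqref{energy}, the value of $\rho'$ at its limit is at least $\rho'(c)+c_0-O(r)$, where $c_0>0$ is independent of $r$. For small $r$ this is impossible.

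Now let $x\in\ell^{-1}(\mathcal C')$, and choose a time at which its trajectory is within $r$ of $(T\cdot c)\times0$. By the previous paragraph, all points of $\ell^{-1}(\mathcal C')$ that are near $x$ in $X^\sigma$ lie in the local stable manifold at that time. So $\ell^{-1}(\mathcal C')$ is embedded.

Finally, let $p=\sum p_jv_j\in C_w$. The quotient $(\mathcal C\cap\{a_{0,j}=p_j\})/T$ is a compact manifold. Triangulate it so finely that each simplex lies in the image of some $\mathcal C'$. The preimages of the open simplices are the required submanifolds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}(b) and (c)]
A manifold in Proposition~\ref{stable} submerses onto $C_w$ with isotropic fibers. Its dimension is therefore at most $m_\sigma+|w|\leq2m_\sigma-2$. For $\lambda\in\sigma$, the set $C_w\cap\cc^{-1}(\lambda)$ lies in the relative boundary of the polytope $C\cap\cc^{-1}(\lambda)$, which has dimension $m_\sigma-\dim\sigma$. Its preimage thus has dimension less than $2m_\sigma-\dim\sigma=\dim\psi^{-1}(\lambda)$. This proves (b).

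The fibers over $C^\sigma_\reg$ are isotropic tori, and the other fibers were decomposed above. It remains to prove connectedness. Let $\cc(p)\in\sigma$, and let $B$ be a small convex open neighborhood of $p$ in $C^\bs$. The part of $\Phi^{-1}(B)$ over the relative interior of $C^\bs$ is a torus bundle over a convex set. It is dense in $\Phi^{-1}(B)$ by (a) and (b). Taking closures and shrinking $B$, we express $\Phi^{-1}(p)$ as a decreasing intersection of compact connected sets.
\end{proof}

\subsection{Flat functions}
\begin{proof}[Proof of Theorem~\ref{general}(d)]
Write $p=\sum_{j\in w}p_jv_j\in C_w$, $\sigma=\sigma(w)$, and $Z=\Phi^{-1}(p)$. On each of the finitely many connected manifolds that make up $Z$, we have $\alpha=\sum p_j\,d\Theta_j$. This follows from \eqref{liouville} if $w$ is singular, and from \eqref{angle} if $w$ is regular.

The same identity holds along any Lipschitz path $\gamma$ in $Z$. To see this, lift $\Theta_j\circ\gamma$ to continuous real functions $\vartheta_j$, and put $G(u)=\sum p_j\vartheta_j(u)-\int_0^u\gamma^*\alpha$. Cover the manifolds by countably many compact balls $B$. On $\gamma^{-1}(B)$, the function $G$ is locally Lipschitz with derivative zero almost everywhere, so its image has measure zero. Thus the interval $G([0,1])$ has measure zero, and $G$ is constant.

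If $s$ is flat, then $|s|$ takes finitely many values on the connected set $Z$, so it is constant. Hence the space of flat functions has dimension at most one. Let $\mathcal U\subset X^\sigma$ be the neighborhood of $Z$ where $A_j>0$ for all $j\in w$.

Suppose $p\in\sS$. Choose $q\geq1$ with all $qp_j\in\Z$. The character of weight $p$ is a regular function on $Y_0$, and its $q$-th power is a positive multiple of $\prod z_j^{qp_j}$. By \eqref{angle}, its phase pulls back to a continuous $q$-th root $\zeta$ of $\exp(i\sum qp_j\Theta_j)$ on $\mathcal U\cap D^\sigma$. By (b), the closed set $X^\sigma\setminus D^\sigma$ has Hausdorff codimension at least two, so it does not disconnect any ball. Hence $\zeta$ extends continuously to $\mathcal U$. By the second paragraph, $\zeta^{-1}|_Z$ is flat.

Conversely, let $s\ne0$ be flat. Let $\widehat{\mathcal U}\subset\mathcal U\times\R^w$ be the covering space of pairs $(x,\vartheta)$ with $\vartheta_j\equiv\Theta_j(x)$, and let $\widehat Z$ be the preimage of $Z$. The continuous function $\hat s=s\,e^{i\sum p_j\vartheta_j}$ takes countably many values on $\widehat Z$, so it is constant on connected subsets.

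Fix $(x,\vartheta)\in\widehat Z$ and points $x_k\in D^\sigma$ converging to $x$. Let $\xi$ be a cocharacter of $\T$. By \eqref{angle}, the loops $u\mapsto\exp(u\xi)x_k$, $0\leq u\leq2\pi$, lift to arcs that start near $(x,\vartheta)$ and along which $\vartheta_j$ grows linearly with slope $\langle v_j,\xi\rangle$. These arcs lie over the fibers $\Phi^{-1}(\Phi(x_k))$, so they stay in a compact subset of $\widehat{\mathcal U}$. A Hausdorff limit of them is a connected subset of $\widehat Z$. It contains both $(x,\vartheta)$ and $(x,(\vartheta_j+2\pi\langle v_j,\xi\rangle)_j)$. Comparing the values of $\hat s$ gives $\langle p,\xi\rangle\in\Z$. Hence $p\in L\cap C=\sS$.
\end{proof}

\section{Example: the affine closure of base affine space}\label{s:base}

This section applies Theorem~\ref{general} to base affine space and defines $F$. It ends with an example showing that singular fibers are unavoidable for some cones.

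\subsection{The integrable system}
Suppose first that $K$ is simply connected, and let $G=K_\C$. Let $\varpi_k$ be the fundamental weights, and let $\mathbf v_k\in V_{\varpi_k}$ be unit highest weight vectors. The ring $R=\bigoplus_\lambda V_\lambda^*$ of functions on base affine space is generated by the $V_{\varpi_k}^*$, so $X=\spec R$ embeds in $\bigoplus V_{\varpi_k}$. We recall the following facts from \cite[Section 6]{GJS}. The cone $\Gamma$ is $\ttt_+^*$, and the pieces of $X$ are its $G$-orbits. The map
\[
K\times\ttt^*_+\to X,\qquad\Big(a,\ \lambda=\sum\lambda_k\varpi_k\Big)\mapsto[a,\lambda]=\sum\sqrt{\lambda_k}\,a\mathbf v_k
\]
induces diffeomorphisms $K/[K_\sigma,K_\sigma]\times\sigma\cong X^\sigma$, where $K_\sigma$ is the stabilizer of the points of $\sigma$. The map $[a,\lambda]\mapsto a\cdot\lambda$ identifies $X/T$ with $\kk^*$.

Condition (X1) holds because $H$ scales the summands $V_{\varpi_k}$ independently. Condition (X2) holds because the tangent spaces of the pieces are spanned by the vector fields of the $G$-action. Take $\langle\varpi_k,\xi_0\rangle=1$ for all $k$. For any choice of Data~\ref{data}, the embedding of $X$ in $\bigoplus V_{\varpi_k}$ extends to a $T$-equivariant linear map $\mathbf x$ on $E$. So $\alpha=\im\partial\|\mathbf x\|^2$ is admissible. Differentiating the formula for $[a,\lambda]$ gives
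\begin{equation}\label{canonical}
\alpha=\langle\lambda,a^{-1}da\rangle,\qquad\psi([a,\lambda])=\lambda.
\end{equation}
Thus the reduction of $X^\sigma$ at $\lambda\in\sigma$ is $\OO_\lambda$.

Data~\ref{data} exist for every $K$. Each extended string cone gives a toric degeneration of $X$ \cite{Ca,AB,Ka}, and so does every valuation as in \cite[Data 5.2]{HL}. In the Rees construction \cite[Section 4.1.2]{HL}, the cocharacter $e$ only has to give the toric part of each of finitely many equations greater weight than the other terms. This is an open condition, as we require. By flatness,
\begin{equation}\label{count}
\#(\Delta_\lambda\cap L)=\dim V_\lambda\qquad(\lambda\in\Lambda\cap\ttt^*_+).
\end{equation}

Let $\Phi$ be given by Theorem~\ref{general}, and define
\[
F(a\cdot\lambda)=\Phi([a,\lambda]).
\]
If $K$ has a torus factor $T_0$, take the product of $X$ with $T^*T_0$, of $\T$ with $T_0$, and of $\Phi$ with the projection to $\ttt_0^*$. Formulas \eqref{canonical} and \eqref{count} and conclusions (a)--(d) remain valid for these products.

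\subsection{A fiber that is not a manifold}
\begin{example}\label{sharp}
Let $K=SU(2)\times SU(2)$, so that $R=\C[x_0,x_1,y_0,y_1]$ with its bigrading. Adjoin generators $u,u_1,u_2$, defined by the first three of the following identities:
\begin{gather*}
x_0y_0-x_1y_1=u,\qquad ux_0-x_1^2y_0=u_1,\qquad uy_1-x_1y_0^2=u_2,\\
u_1y_1-u_2x_0=ux_1y_0,\qquad u_1y_0-u_2x_1=u^2.
\end{gather*}
The five left sides define a normal toric fourfold $X_\sS$. Indeed, grade the normal toric ring $\C[s,t,r,a,b,u]/(us-t^3ab)$ by the degrees $(1,1,1,-1,-1,0)$. Its degree zero part is generated by $u$ and
\[
(x_0,x_1,u_1)=(sa,ta,ra),\qquad(y_1,y_0,u_2)=(sb,tb,rb).
\]
The relations are the three $2\times2$ minors, together with $a$ and $b$ times the defining equation. These are the five left sides. Give $x_0,y_1$ weight $0$, give $x_1,y_0$ weight $-1$, give $u$ weight $-3$, and give $u_1,u_2$ weight $-4$. Then each left side is homogeneous, of greater weight than the right side. For cocharacters near this direction, the flat limit of $X$ is a four-dimensional subscheme of the integral fourfold $X_\sS$, so it equals $X_\sS$. We have an instance of Data~\ref{data}.

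Take $\lambda=(1,1)$. The quotient of $X_\sS$ at $\lambda$ is the surface $\{us=t^3\}\subset\mathbb P(1,1,2,3)$, with coordinates $s,t,u,r$. The substitution $(s,t,u,r)=(\mathrm x^3,\mathrm{xy},\mathrm y^3,\mathrm z)$ identifies it with $\mathbb P(1,2,9)$. Over its smooth locus $U$ we have $ab\neq0$ and $(s,u)\neq0$, so $X_\sS$ is smooth there. By Theorem~\ref{general}(a), $U$ embeds symplectically in $\OO_\lambda\cong S^2\times S^2$. The complement $Z$ is the union of the fibers over the two singular vertices of $\Delta_\lambda$.

The set $U$ is a free $\C^\times$-quotient of the complement of two lines in $\C^3$, which is $2$-connected. So $H_2(U)\cong\Z$, via the degree of $\OO(1)$. The curve $\mathrm x^{18}+\mathrm y^9+\mathrm z^2=0$ has degree one, and hence generates. Its self-intersection is $18$ and its first Chern number is $12$. Its class $(k,l)$ in $S^2\times S^2$ therefore satisfies $2kl=18$ and $2(k+l)=12$, so $(k,l)=(3,3)$. By duality,
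\[
\check H^2(Z;\Z)\cong H_2(\OO_\lambda,U)\supset\Z^2/\Z(3,3),
\]
which has $3$-torsion. No closed manifold of dimension at most two has $3$-torsion in $H^2$. So one of the two fibers is not an isotropic manifold. This argument uses only the embedding of $U$, so it applies to \emph{every} system with the same toric part.
\end{example}

\section{Collective integrable systems on Hamiltonian $K$-manifolds}

This section pulls $F$ back to Hamiltonian $K$-manifolds and proves the results in the introduction.

\subsection{Bohr--Sommerfeld fibers}
Let $\LL$ be an equivariant prequantum line bundle on $M$, and let $\mu(x)=\lambda\in\ttt_+^*$. The group action trivializes the pullback of $\LL$ under $K\to M$, $a\mapsto ax$. By Kostant's formula, the connection becomes $d+i\langle\lambda,a^{-1}da\rangle$. If $\lambda\in\Lambda$, let $e^\lambda$ be the corresponding character of $K_\lambda$.

\begin{proposition}\label{BS}
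Suppose that $\mu^{-1}(\OO_\lambda)=K\cdot x$, and let $p\in\Delta_\lambda$. Then $\mu_\T^{-1}(p)$ is Bohr--Sommerfeld if and only if $p\in L$ and the stabilizer $K_x$ acts on $\LL_x$ by $e^\lambda$. In that case its flat sections form a line.
\end{proposition}
\begin{proof}
Let $Z'=\{a\in K\mid F(a\cdot\lambda)=p\}$, so that $\mu_\T^{-1}(p)=Z'\cdot x$. Lipschitz paths lift through smooth fiber bundles. Hence flat sections over $Z'\cdot x$ correspond to functions $s\colon Z'\to\LL_x$ that are flat for $\langle\lambda,a^{-1}da\rangle$ and satisfy $s(ab)=b^{-1}s(a)$ for $b\in K_x$.

The set $Z'$ is the preimage of $\Phi^{-1}(p)$ under the bundle $a\mapsto[a,\lambda]$, which has connected fibers. By \eqref{canonical} and Theorem~\ref{general}(d), the flat functions on $Z'$ form a line if $p\in L$, and vanish otherwise. If $p\in L$, then $\lambda\in\Lambda$, and flatness along the connected group $K_\lambda$ forces $s(ab)=e^\lambda(b)^{-1}s(a)$ for $b\in K_\lambda$. Since $K_x\subset K_\lambda$, the claim follows.
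\end{proof}

\subsection{Proof of main theorem and applications}
\begin{proof}[Proof of Theorem~\ref{main}]
The map $X^\sigma\to K\cdot\sigma$ is the quotient by the free action of $T/T^\sigma$, and the reduced spaces are the coadjoint orbits. So Theorem~\ref{general}(a)--(c) show that $F$ is a completely integrable system with connected fibers, that $F(\OO_\lambda)=\Delta_\lambda$, and that (D) holds. Property (E) is Proposition~\ref{BS} for $M=\OO_\lambda$ and $\LL=K\times_{K_\lambda}\C_\lambda$, combined with \eqref{count}.

(A) By the principal cross-section theorem \cite[Theorem 3.1]{LMTW}, $S=\mu^{-1}(\sigma)$ is a connected symplectic manifold on which $[K_\sigma,K_\sigma]$ acts trivially, and $K\cdot S\cong K\times_{K_\sigma}S$ is open and dense in $M$. The pullback of $\omega$ to $K\times S$ is $\omega_S-d\langle\mu,a^{-1}da\rangle$. By \eqref{canonical}, the map $(y,[a,\mu(y)])\mapsto ay$ identifies the reduction of $S\times X^\sigma$ at $\mu-\psi=0$ with $K\cdot S$. It identifies the reduction of $S\times D^\sigma$ with $D$. The $\T$-action on $D^\sigma$ commutes with $T$ and preserves $\psi$. It therefore descends to $D$, with moment map $\mu_\T$.

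By Theorem~\ref{general}(b), $D$ is dense in every $K$-orbit of $K\cdot S$. The submersion $\psi\colon D^\sigma\to\sigma$ is surjective, and has connected fibers because $C^\sigma_\reg\cap\Delta_\lambda$ is convex. So the fiber product $S\times_\sigma D^\sigma$ is connected, and so is its quotient $D$.

(B) The complexity of a Hamiltonian torus action is half the dimension minus the generic rank of the moment map, and the complexity of $M$ is by definition that of $S$. Over the relative interior of $C^\bs$, the map $F|_{K\cdot\sigma}$ is a submersion whose fibers are Lagrangian in the coadjoint orbits. At generic points we therefore have
\[
\operatorname{rank}d\mu_\T=\tfrac12\dim\OO_\lambda+\operatorname{rank}d(\mu|_S).
\]
The claim follows from $\dim M=\dim\OO_\lambda+\dim S$.

(C) The formula for the image follows from $F(\OO_\lambda)=\Delta_\lambda$. If $\mu$ is proper, its fibers are connected and $\mu(M)\cap\ttt_+^*$ is convex; this set is a polytope if $M$ is compact \cite[Theorem 1.1]{LMTW}. Each $\Delta_\lambda$ is bounded, so the claims about the image follow. Finally, $\mu_\T^{-1}(p)=Z'\cdot\mu^{-1}(\lambda)$, where $\lambda=\cc(p)$ and $Z'$ is the connected set in the proof of Proposition~\ref{BS}.
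\end{proof}

\begin{proof}[Proof of Corollary~\ref{RR}]
On the orbit $\mu^{-1}(\OO_\lambda)$, the form $\omega$ is pulled back from $\OO_\lambda$. So the first claim follows from (D). By the theorem of Meinrenken and Sjamaar \cite[Section 2]{MS}, the multiplicity of $V_\lambda$ in the index is the Riemann--Roch number of the reduced space at $\lambda$, with the line bundle induced by $\LL\otimes\C_{-\lambda}$. Here the reduced space is empty or a point. In the second case that number is $\dim(\LL_x\otimes\C_{-\lambda})^{K_x}$, where $\mu(x)=\lambda$. Now apply Proposition~\ref{BS} and \eqref{count}.
\end{proof}

\begin{example}[Cotangent bundles]\label{PW}
The action of $K\times K$ on $T^*K$ is multiplicity-free, and the prequantum bundle is equivariantly trivial. The moment image is the union of the orbits through the points $(\lambda,-\lambda)$. There is a point over $(\lambda,-\lambda)$ whose stabilizer is the diagonal copy of $K_\lambda$, and for integral $\lambda$ the character $e^{(\lambda,-\lambda)}$ is trivial on it. By Proposition~\ref{BS}, the Bohr--Sommerfeld fibers of $(F\times F)\circ\mu$ are indexed by
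\[
\bigsqcup_{\lambda\in\Lambda\cap\ttt^*_+}(\Delta_\lambda\cap L)\times(\Delta_{-w_0\lambda}\cap L),
\]
where $w_0$ is the longest Weyl group element. This set also indexes a basis of $\bigoplus V_\lambda\otimes V_\lambda^*$. So the real polarization recovers the whole Peter--Weyl decomposition of $L^2(K)$.
\end{example}

\subsection{Gromov width of coadjoint orbits}
The gluing of potentials in the following proof is taken from \cite{WN}. What remains is to find a chart in which the K\"ahler potential grows fast enough, and this does not require $\lambda$ to be rational.

\begin{proof}[Proof of Theorem~\ref{width}]
The upper bound is the main result of \cite{CC}. Write $\lambda=\sum_{k\in I}\lambda_k\varpi_k$ with all $\lambda_k>0$. The minimum in the theorem is $m=\min_{k\in I}\lambda_k$. Identify $\OO_\lambda$ with $G/P$, and let $\mathfrak u$ be the nilradical of the opposite parabolic subalgebra. On the open cell $\exp(\mathfrak u)P/P$, the symplectic form is, up to sign, $i\partial\bar\partial\phi$, where
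\[
\phi(x)=\sum_{k\in I}\lambda_k\log\|\exp(x)\mathbf v_k\|^2.
\]

Put $\mathbf v=\bigotimes_{k\in I}\mathbf v_k$. The map $x\mapsto x\mathbf v$ is injective on $\mathfrak u$. Let $y(x)$ be the orthogonal projection of $\exp(x)\mathbf v$ to $\mathfrak u\mathbf v$. Comparing weights, each root coordinate of $y(x)$ is the same coordinate of $x$ plus a polynomial in the coordinates of smaller height. So $y$ is a biholomorphism $\mathfrak u\to\mathfrak u\mathbf v$. Since $\|\exp(x)\mathbf v_k\|\geq1$, we obtain
\[
\phi\geq m\log\|\exp(x)\mathbf v\|^2\geq m\log(1+|y|^2).
\]

Fix $0<m'<m$ and $r>0$. Choose a constant $c$ such that $\phi'=m'\log(1+|y|^2)+c$ exceeds $\phi+1$ on $\{|y|\leq r\}$. Outside a compact set, $\phi$ exceeds $\phi'+1$. A regularized maximum of $\phi$ and $\phi'$ is strictly plurisubharmonic. It defines a K\"ahler form on $G/P$ in the original cohomology class, so by Moser's theorem the two forms are symplectomorphic. For the new form, $\{|y|<r\}$ is a Fubini--Study ball. It is symplectomorphic to the standard ball of capacity $2\pi m'r^2/(1+r^2)$. Let $r\to\infty$ and $m'\to m$.
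\end{proof}

\appendix
\section{Proof of Proposition~\ref{fiber}}\label{app}

A generic family of real functions has degenerate critical points, so (Y3) cannot come from a real perturbation. We instead build the functions from a Lefschetz-type flag. Then degeneracy occurs only along a complex hypersurface of parameters, and a sufficiently extreme diagonal translate avoids it.

The first lemma is a form of Thom's condition. Its proof is the usual conormal argument; compare \cite{HMS}.

\begin{lemma}\label{thom}
The cocharacter $e$ in Data~\ref{data} can be chosen with the following property. For all $\sigma$ and $\xi\in\Lie(\T)$, the distance from $\xi(z)$ to $T_z(e(t)X^\sigma)$ tends to zero as $t\to0$, uniformly for $z\in e(t)X^\sigma$ in a bounded subset of $E$.
\end{lemma}
\begin{proof}
Let $\mathcal N\subset E\times E^*$ be the closure of the conormal bundle of $X^\sigma$. It is invariant under $H$ and under scaling of covectors, so its ideal is homogeneous for a positive grading. By finiteness of the Gr\"obner fan \cite[Chapters 1 and 2]{St}, the limit $\mathcal N_0$ of $e(t)\mathcal N$ is the same for all $e$ in some nonempty open subcone of the cone in Data~\ref{data}. We may use one subcone for all $\sigma$.

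Fix $e$ in this subcone and $(z,\zeta)\in\mathcal N_0$. By curve selection there is a holomorphic arc $(z(u),\zeta(u),t(u))$ through $(z,\zeta,0)$ such that, for $u\neq0$, we have $t(u)\ne0$ and $\zeta(u)$ is conormal to $e(t(u))X^\sigma$ at $z(u)$. Then $e(t(u))^{-1}z(u)$ is a curve in $X^\sigma$, so
\[
\sum_j\zeta_j\,dz_j=\Big(\sum_j\langle v_j,e\rangle z_j\zeta_j\Big)\frac{dt}{t}
\]
along the arc. Taking the residue at $u=0$ gives $\langle\sum z_j\zeta_jv_j,e\rangle=0$. This holds for every $e$ in the subcone, so $\sum z_j\zeta_jv_j=0$ on $\mathcal N_0$. Thus every limit of unit conormal vectors annihilates $\xi(z)$, and the lemma follows by compactness.
\end{proof}

Next we introduce the invariant functions. Fix any nonempty $w\subset\{1,\dots,n\}$, and write $z=(b,u)\in\C^w\times\C^{w^c}$. Let $\mathcal M$ be the lattice of $\nu\in\Z^{w^c}$ such that $b^{\nu'}u^\nu$ is $H$-invariant for some $\nu'\in\Z^w$. Choose $\nu'$ to depend linearly on $\nu$. Let $q>0$ be a common multiple of the total degrees of finitely many generators of the monoid $\mathcal M^+=\mathcal M\cap\N^{w^c}$. Let $\mathcal P_w$ be the span of the monomials $u^\nu$, $\nu\in\mathcal M^+$, of total degree at most $q$. For $f=\sum f_\nu u^\nu\in\mathcal P_w$, put
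\[
\tilde f=\sum f_\nu b^{\nu'}u^\nu.
\]
Extend $\nu\mapsto\nu'$ to $\mathbb Q^{w^c}$ and choose logarithms of the $b_j$. This gives a diagonal matrix $x(b)$ that maps $\{\pi=b\}$ to $\{\pi=(1,\dots,1)\}$ and carries $\tilde f$ to $f$. We can choose $x(b)$ within a compact subset of $(\C^\times)^n$ as $b$ ranges over the compact set $\overline{B_w}\cap\Sigma$.

\begin{lemma}\label{milnor}
There are $\delta>0$ and a nonempty open set $\mathcal F_w\subset\mathcal P_w^n$ with the following property. Let $(f_1,\dots,f_n)\in\mathcal F_w$. Let $z\in\overline{O_w}\cap\Sigma$ have a visible index outside $w$. Let $\Pi\subset E$ be a complex subspace that contains $T_z(H\cdot z)$ and is within $\delta$ of each vector $\partial/\partial\theta_j$ at $z$. Then there is $\tau\in\Pi\cap\ker d\pi$ such that
\[
d\rho_2(\tau)>0,\qquad d\rho_1(\tau)\geq0,\qquad d\big(|\tilde f_1|^2+\dots+|\tilde f_l|^2\big)(\tau)\geq0\quad\text{for all }l.
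\]
\end{lemma}
\begin{proof}
Call $I\subset w^c$ \emph{null} if it supports no nonzero element of $\mathcal M^+$. If $I$ is not null, the forms of degree $q$ in $\mathcal P_w$ have no common zero on $(\C^\times)^I$. By Bertini's theorem, there are such forms $f^0_1,\dots,f^0_n$ for which zero is a regular value of $(f_1^0,\dots,f_l^0)$ on $(\C^\times)^I$, for every $l$ and every non-null $I$. Since $|I|<n$, the $n$ forms have no common zero there.

We claim that a small neighborhood of $f^0$ and a small $\delta$ will do. If not, there are counterexamples with $f^{(k)}\to f^0$, $\delta_k\to0$, $z_k\to z=(b,u)$ and $\Pi_k\to\Pi$. Let $I\ne\emptyset$ be the support of $u$. Then $\Pi\supset\C^{w\cup I}$. We will find $\tau_k\in\Pi_k\cap\ker d\pi$ that satisfy the third inequality for large $k$ and converge to a vector $\tau\in\C^I$ with $d|z_j|^2(\tau)>0$ for all $j\in I$. For large $k$, every index visible at $z_k$ lies in $w\cup I$. So \eqref{aj} then gives the first two inequalities, a contradiction.

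Suppose $I$ is null. By Gordan's theorem of the alternative, there is $\xi\in\ttt$ such that $\langle\cc(v_j),\xi\rangle$ is zero for $j\in w$ and positive for $j\in I$. Take $\tau_k=-i\xi(z_k)$. This vector annihilates every $H$-invariant function.

Suppose $I$ is not null. Let $l_0$ be the first index with $\tilde f^0_{l_0}(z)\neq0$, and take $\tau=(0,u)$. Euler's identity gives $d\tilde f^0_l(\tau)=q\tilde f_l^0(z)$. The covectors $dz_j$, $j\in w$, and $d\tilde f^0_l$, $l<l_0$, are independent on $\Pi$ and vanish on $\tau$. So there are $\tau_k\in\Pi_k$ converging to $\tau$ and annihilated by the corresponding covectors for $f^{(k)}$ at $z_k$. The third expression is then zero for $l<l_0$, and has a positive limit for $l\geq l_0$.
\end{proof}

Call holomorphic functions $f_1,\dots,f_n$ on a complex manifold $\mathcal S$ of dimension less than $n$ a \emph{Lefschetz tuple} if the following holds for each $l$. On $\{f_1=\dots=f_{l-1}=0\}$, the function $f_l$ has zero as a regular value and has only nondegenerate critical points. On a smooth affine variety, a general tuple of affine linear functions has this property, by the theorems of Bertini and Sard.

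\begin{lemma}\label{morse}
Consider a smooth family of complex manifolds, with a Lefschetz tuple on each member depending smoothly on the parameter. Let $\phi$ be a smooth real function on the total space, and let $\mathcal Q$ be a compact subset of the total space. There are constants $N_1\geq\dots\geq N_n>0$ such that all fiberwise critical points of $\phi+\sum N_l|f_l|^2$ in $\mathcal Q$ are nondegenerate.
\end{lemma}
\begin{proof}
The common zero set of the $f_l$ is empty. By descending induction on $l$, it suffices to treat a single function $f$, assuming that the critical points of $\phi|_{\{f=0\}}$ in $\mathcal Q$ are nondegenerate. Take critical points of $\phi+N'|f|^2$ in $\mathcal Q$, with $N'\to\infty$, that converge to a point $z$. We show that they are eventually nondegenerate.

If $f(z)\neq0$, then $z$ is a critical point of $f$, and hence a nondegenerate critical point of $|f|^2$. The Hessians divided by $N'$ converge to the Hessian of $|f|^2$ at $z$. If $f(z)=0$, use $f$ as a local coordinate. Then $z$ is a critical point of $\phi|_{\{f=0\}}$, with nondegenerate Hessian $B$. The Hessians have the form
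\[
\begin{pmatrix}B+o(1)&O(1)\\O(1)&2N'\,\mathrm{Id}+O(1)\end{pmatrix},
\]
which is invertible for large $N'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fiber}]
Fix $\delta>0$ that works in Lemma~\ref{milnor} for all $w$ and satisfies $\delta\leq\frac12\sqrt{\eta/n}$. Fix $e$ as in Lemma~\ref{thom}.

\textbf{Choice of the functions.} For $x\in(\C^\times)^n$, let $\mathcal S_w(x)$ be the fiber of $\pi$ over $(1,\dots,1)$ in $xX^{\sigma(w)}$. It is closed in $E$. For general $x$ it is a regular fiber, by generic smoothness. Since $H_w$ acts freely, $\mathcal S_w(x)/H_w$ is then a smooth affine variety, and the monomials in $\mathcal P_w$ embed it in an affine space. So a general $f\in\mathcal P_w^n$ is a Lefschetz tuple on it.

The set of pairs $(x,f)$ with these properties is constructible, so it contains a nonempty Zariski open set. We can therefore fix $f\in\mathcal F_w$ and a nonzero Laurent polynomial $\mathcal D_w$ such that the properties hold whenever $\mathcal D_w(x)\neq0$. Do this for every $w$, and put $\mathcal D=\prod_w\mathcal D_w$.

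\textbf{Choice of $\KK$ and $g$.} After division by a power of $t$, the polynomial $\mathcal D(xe(t))$ converges as $t\to0$ to a nonzero Laurent polynomial $\mathcal D_0(x)$. Choose a generic $\gamma\in\R^n$, and let $g=\operatorname{diag}(\exp(s\gamma_j))$, with $s$ large. A single monomial dominates $\mathcal D_0(xg)$ for $x$ in any fixed compact set. So for large $s$, and then all small $t$,
\begin{equation}\label{avoid}
\mathcal D(x(b)ge(t))\neq0\qquad\text{for all }w\text{ and all }b\in\overline{B_w}\cap\Sigma.
\end{equation}
By \cite[Theorem 8.3]{St}, the zero set of the $\gamma$-initial ideal of $X_\sS$ is $\bigcup_{w\in\KK}\C^w$, where $\KK$ is the regular triangulation defined by $\gamma$. All limit points of $gX_\sS$ as $s\to\infty$ lie in this set. Given $\delta'>0$, we can thus take $s$ large, and then $t$ small, so that
\[
J'(z)=\{k\mid|z_k|\geq\delta'\}\in\KK\qquad\text{for all }z\in(Y_0\cup Y_t)\cap\Sigma.
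\]
For $\delta'\leq\sqrt\eta$ this gives (Y1).

\textbf{Tangent spaces.} The vectors $v_k$, $k\in J'(z)$, are independent. So for each $j$ there is $\xi\in\Lie(\T)$ with $\langle v_k,\xi\rangle=\delta_{jk}$ for all $k\in J'(z)$. We can take $\xi$ from a finite set that depends only on $v_1,\dots,v_n$. Then $\xi(z)-\partial/\partial\theta_j=O(\delta')$, with a constant independent of $g$. Choose $\delta'$ so that this difference is less than $\delta/2$, and fix $g$ accordingly. Since $g$ commutes with $\T$, Lemma~\ref{thom} applies to $Y_t$. Hence, for small $t$, each $\partial/\partial\theta_j$ is within $\delta$ of $T_zY_t^\sigma$ at all $z\in Y_t^\sigma\cap\Sigma$. Visible coordinates satisfy $|z_j|\geq\sqrt\eta$ on $\Sigma$, so (Y2) follows from our bound on $\delta$.

\textbf{Critical points.} Fix such a $t$ and $w\in\KK$, and put $\sigma=\sigma(w)$. By homogeneity, it suffices to treat the fibers $\mathcal S_b=Y_t^\sigma\cap\pi^{-1}(b)$ with $b\in\overline{B_w}\cap\Sigma$. On $\mathcal S_b\cap O_w$ we have $\rho_0=1$. By \eqref{avoid}, $\mathcal S_b$ is a regular fiber and $\tilde f$ is a Lefschetz tuple on $\mathcal S_b/H_w$.

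The $H_w$-orbits in $\mathcal S_b$ are free and closed. On each of them, $\rho_2$ induces a proper function on the vector space $H_w/T_w$ with positive definite Hessian. Its minimum value $\phi$ is therefore a smooth function on the family $\mathcal S_b/H_w$. The critical $T_w$-orbits of $\rho_2+\sum N_l|\tilde f_l|^2$ on $\mathcal S_b$ correspond to the critical points of $\phi+\sum N_l|\tilde f_l|^2$ on the quotient, and this correspondence preserves nondegeneracy.

Let $\mathcal Q$ be the image of the compact set where $|z_j|^2\leq\eta$ for all $j\notin w$. Choose the $N_l$ by Lemma~\ref{morse}, and set $f_{w,l}=\sqrt{N_l}\,\tilde f_l$. Since $N_1\geq\dots\geq N_n$, the function $\sum|f_{w,l}|^2$ is a nonnegative combination of the partial sums in Lemma~\ref{milnor}. That lemma, with $\Pi=T_zY_t^\sigma$, shows that the function in (Y3) has no critical point at which an index outside $w$ is visible. Where no such index is visible, $\rho_1$ is locally constant along the fibers, and the critical orbits are nondegenerate by the choice of the $N_l$. This proves (Y3).
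\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} M.~Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).
\bibitem{AHLL} A.~Alekseev, B.~Hoffman, J.~Lane, and Y.~Li, \emph{Action-angle coordinates on coadjoint orbits and multiplicity free spaces from partial tropicalization}, arXiv:2003.13621.
\bibitem{AB} V.~Alexeev and M.~Brion, \emph{Toric degenerations of spherical varieties}, Selecta Math. 10 (2004).
\bibitem{Bi} P.~Biran, \emph{Lagrangian barriers and symplectic embeddings}, Geom. Funct. Anal. 11 (2001).
\bibitem{BMZ} D.~Bouloc, E.~Miranda, and N.~T.~Zung, \emph{Singular fibers of the Gelfand--Cetlin system on $\mathfrak u(n)^*$}, arXiv:1803.08332.
\bibitem{Ca} P.~Caldero, \emph{Toric degenerations of Schubert varieties}, Transform. Groups 7 (2002).
\bibitem{CL} J.~Carlson and J.~Lane, \emph{The topology of Gelfand--Zeitlin fibers}, arXiv:2107.02721.
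\bibitem{CC} A.~Caviedes Castro, \emph{Upper bound for the Gromov width of coadjoint orbits of compact Lie groups}, J. Lie Theory 26 (2016).
\bibitem{CKO} Y.~Cho, Y.~Kim, and Y.-G.~Oh, \emph{Lagrangian fibers of Gelfand--Cetlin systems}, Adv. Math. 372 (2020).
\bibitem{CP} P.~Crooks and M.~Pound, \emph{Generalized Gelfand--Cetlin data and abelianization}, arXiv:2610.05422.
\bibitem{CW} P.~Crooks and J.~Weitsman, \emph{The double Gelfand--Cetlin system, invariance of polarization, and the Peter--Weyl theorem}, arXiv:2303.18113.
\bibitem{EM} J.~D.~Evans and M.~Mauri, \emph{Constructing local models for Lagrangian torus fibrations}, Ann. H. Lebesgue 4 (2021).
\bibitem{FLP} X.~Fang, P.~Littelmann, and M.~Pabiniak, \emph{Simplices in Newton--Okounkov bodies and the Gromov width of coadjoint orbits}, Bull. Lond. Math. Soc. 50 (2018).
\bibitem{Fe} N.~Fenichel, \emph{Geometric singular perturbation theory for ordinary differential equations}, J. Differential Equations 31 (1979).
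\bibitem{Fu} W.~Fulton, \emph{Introduction to toric varieties}, Princeton University Press, 1993.
\bibitem{GJS} V.~Guillemin, L.~Jeffrey, and R.~Sjamaar, \emph{Symplectic implosion}, Transform. Groups 7 (2002).
\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{The Gelfand--Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. 52 (1983).
\bibitem{HK} M.~Harada and K.~Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015).
\bibitem{HMS} J.-P.~Henry, M.~Merle, and C.~Sabbah, \emph{Sur la condition de Thom stricte pour un morphisme analytique complexe}, Ann. Sci. \'Ecole Norm. Sup. 17 (1984).
\bibitem{HPS} M.~Hirsch, C.~Pugh, and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.
\bibitem{HL} B.~Hoffman and J.~Lane, \emph{Stratified gradient Hamiltonian vector fields and collective integrable systems}, J. Eur. Math. Soc., doi:10.4171/JEMS/1659. Numbering follows arXiv:2008.13656.
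\bibitem{Ka} K.~Kaveh, \emph{Crystal bases and Newton--Okounkov bodies}, Duke Math. J. 164 (2015).
\bibitem{LMTW} E.~Lerman, E.~Meinrenken, S.~Tolman, and C.~Woodward, \emph{Non-abelian convexity by symplectic cuts}, Topology 37 (1998).
\bibitem{MS} E.~Meinrenken and R.~Sjamaar, \emph{Singular reduction and quantization}, Topology 38 (1999).
\bibitem{Pa} M.~Pabiniak, \emph{Gromov width of non-regular coadjoint orbits of $U(n)$, $SO(2n)$ and $SO(2n+1)$}, arXiv:1302.7213.
\bibitem{St} B.~Sturmfels, \emph{Gr\"obner bases and convex polytopes}, Amer. Math. Soc., 1996.
\bibitem{WN} D.~Witt Nystr\"om, \emph{Canonical growth conditions associated to ample line bundles}, Duke Math. J. 167 (2018).
\bibitem{Wo} C.~Woodward, \emph{The classification of transversal multiplicity-free group actions}, Ann. Global Anal. Geom. 14 (1996).
\end{thebibliography}
\end{document}
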